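\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PsAut}{PsAut}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Psef}{Psef}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\rk}{rk}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
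\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}

\begin{document}

\title[The cone conjecture for large Hodge numbers]{On the cone conjecture for Calabi-Yau 3-folds with large Hodge numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective Calabi-Yau 3-fold with Euler number $e(X)\neq 0$. We prove Morrison's cone conjecture for $X$, for both the nef cone and the movable cone, if $h^{2,1}\geq 130$ or $3h^{1,1}-2h^{2,1}\geq 258$. In particular, every Calabi-Yau 3-fold with $|e(X)|>256$ satisfies the conjecture and has finitely many minimal models up to isomorphism. We assume no fibration, automorphism or explicit construction of $X$.
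\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The subject of this paper is the following conjecture of Morrison \cite{Mor93, Mor96}. The notation is explained in Definitions \ref{def:CY} and \ref{def:cones}.

\begin{conjecture}[The Morrison cone conjecture]
\label{conj:cone}
For every Calabi-Yau 3-fold $X$:
\begin{enumerate}
\item the action of $\Aut(X)$ on $\Nef^{+}(X)$ has a rational polyhedral fundamental domain;
\item the action of $\PsAut(X)$ on $\Mov^{+}(X)$ has a rational polyhedral fundamental domain.
\end{enumerate}
\end{conjecture}

Kawamata \cite{Kaw97} and Totaro \cite{Tot10} extended the conjecture to fiber spaces and to klt pairs, and much of the progress has come from these extensions. J.~Li \cite{Li23} considered smooth 3-folds $Y$ with a K3 fibration whose fiber is anticanonical. When $H^3(Y,\mathbb{C})=0$, she showed that the codimension one faces of the movable cone form finitely many orbits. F.~Xu proved the full conjecture for these 3-folds \cite{Xu24}, and then for all rationally connected klt Calabi-Yau pairs of dimension three \cite{Xu26}. These arguments use the anticanonical fibration or $K$-negative extremal rays. Neither is available when $K_X=0$.

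For Calabi-Yau 3-folds themselves the conjecture is open. It is known for particular families, such as those in \cite{GM93, CO15, GLSW24}, and in Picard number two when the relevant group is infinite \cite{LP13, Ogu14}. Some of its consequences, such as finiteness of polarizations of given degree, hold in general \cite{Sze99, Ser26}. We prove the conjecture under a condition on the Hodge numbers alone.

\begin{definition}
\label{def:CY}
A \emph{Calabi-Yau 3-fold} is a smooth complex projective 3-fold $X$ with $K_X\sim 0$ and finite fundamental group. Its Picard number is $\rho=h^{1,1}$, and its Euler number is $e(X)=2(h^{1,1}-h^{2,1})$. We write $\PsAut(X)$ for the group of birational self-maps of $X$. All of them are isomorphisms in codimension one.
\end{definition}

\begin{definition}
\label{def:cones}
We write $\Nef(X)\subset\Mov(X)\subset\Psef(X)$ for the closed nef, movable and pseudoeffective cones in the real N\'eron-Severi space $N^1(X)$. The cones $\Nef^+(X)$ and $\Mov^+(X)$ are the convex hulls of the rational points of $\Nef(X)$ and $\Mov(X)$.
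\end{definition}

Our main result is the following.

\begin{theorem}
\label{thm:main}
Let $X$ be a Calabi-Yau 3-fold with $e(X)\neq 0$. Suppose that
\[
h^{2,1}(X)\geq 130\qquad\text{or}\qquad 3h^{1,1}(X)-2h^{2,1}(X)\geq 258 .
\]
Then both parts of Conjecture \ref{conj:cone} hold for $X$, and $X$ has finitely many minimal models up to isomorphism.
\end{theorem}

\begin{remark}
The hypotheses hold if $|e(X)|>256$, and also if $e(X)\ne0$ and $h^{1,1}(X)\geq 172$. We do not prove the conjecture for all Calabi-Yau 3-folds. The theorem shows that a counterexample has either $e(X)=0$, or $h^{1,1}\leq 171$ and $h^{2,1}\leq 129$.
\end{remark}

\begin{remark}
\label{rem:effective}
Kawamata and Totaro state the conjecture for $\Nef(X)\cap\Eff(X)$ and $\Mov(X)\cap\Eff(X)$. These cones equal $\Nef^+(X)$ and $\Mov^+(X)$ if nef line bundles on Calabi-Yau 3-folds are semiample, which is a special case of the main theorem of the preprint \cite{OAI26}. With that result, Theorem \ref{thm:main} gives their form of the conjecture too. We use \cite{OAI26} nowhere else.
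\end{remark}

The proof is based on an analogue of the Hermite invariant of a quadratic form.

\begin{definition}
Let $\cS(X)$ be the set of nonzero integral classes in $\Psef(X)$. For a nef and big class $L\in N^1(X)$, put
\[
m(L)=\inf_{D\in\cS(X)}\frac{L^2\cdot D}{(L^3)^{2/3}} .
\]
\end{definition}

The first ingredient is a criterion, valid for all Hodge numbers.

\begin{theorem}
\label{thm:criterion}
Let $X$ be a Calabi-Yau 3-fold. Suppose there is a constant $R$ such that $m(L)\leq R$ for every ample class $L$ on every minimal model of $X$. Then both parts of Conjecture \ref{conj:cone} hold for $X$, and $X$ has finitely many minimal models up to isomorphism.
\end{theorem}

The second ingredient restricts the Chern numbers when $m$ is unbounded.

\begin{theorem}
\label{thm:estimate}
Let $X_i$ be a sequence of Calabi-Yau 3-folds with the same Euler number $e$. Let $L_i$ be a nef class on $X_i$ with $L_i^3=1$, which is ample or a positive multiple of a rational class. Suppose that $m(L_i)\to\infty$, and that each $L_i$ has degree zero on at least $n$ irreducible curves, where $n\ge0$. Then the sequence $c_2(X_i)\cdot L_i$ is bounded, and each of its limit points $c$ satisfies
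\[
\max\{\,2n-e,\; n+e\,\}\;\leq\; 20\,(c/6)^{3/2}\;\leq\; 256 .
\]
\end{theorem}

The proof of Theorem \ref{thm:criterion} adapts Voronoi's theory of perfect forms, which was extended to convex cones by Koecher \cite{Koe60} and Looijenga \cite{Loo14}. For Theorem \ref{thm:estimate} we count jets along the diagonal of $X\times X$ and compare the result with Segre numbers of the tangent and cotangent bundles.

The work closest in method is that of K.~Xu \cite{KXu26}, who bounds the Hodge numbers of Calabi-Yau 3-folds. One of his proofs counts the curves contracted on a face of the nef cone, and the other uses jets along the diagonal. Segre numbers were used to bound Chern numbers of polarized Calabi-Yau 3-folds in \cite{Kan26}. We also use the differentiation method of Ein, K\"uchle and Lazarsfeld \cite{EKL95} in the manner of Nakamaye \cite{Nak05}. The last step of Lemma \ref{lem:bigNef} is an algebraic form of Demailly's principle that small singularities allow only small negativity on curves \cite{Dem92}.

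Section \ref{sec:examples} contains examples. These include a 3-fold with infinite pseudoautomorphism group, and double covers of 3-folds of the kind studied in \cite{Li23}.

\section{Proof of main theorem}
\label{sec:proof}

We will use the following standard facts about a Calabi-Yau 3-fold $X$.

\begin{enumerate}
\item[(F1)] The minimal models $X'$ of $X$ are smooth, are connected by flops, and have the same Hodge numbers \cite{Kol89}. We identify $N^1(X')$ with $N^1(X)$.
\item[(F2)] The big cone has a locally finite, locally rational polyhedral decomposition into chambers, one for each birational contraction $X\dashrightarrow X'$ to a projective $\QQ$-factorial 3-fold \cite{Kaw97, BCHM10}. Such an $X'$ has canonical singularities. Let $y=P(y)+N(y)$ be the divisorial Zariski decomposition \cite{Nak04}. On the chamber of $X'$, the class $P(y)$ is the pullback of the pushforward of $y$ to $X'$. The chambers inside $\Mov(X)$ are cut out by the nef cones of the minimal models.
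\item[(F3)] The class $c_2(X)$ is nonnegative on $\Nef(X)$. If $X\dashrightarrow X'$ is the flop of an extremal ray spanned by a curve $C$, then the linear form $c_2(X')-c_2(X)$ is a positive multiple of the class of $C$ (see \cite{Wil99, Wil21}).
\item[(F4)] If $A$ and $B$ are nef classes on a projective variety of dimension $d$, the sequence $A^{d-j}\cdot B^j$ is log concave. If moreover $A^d>d\,A^{d-1}\cdot B$, then $A-B$ is big (Siu's inequality). See \cite{Laz04}.
\end{enumerate}

The plan is as follows. When $m(L)$ is large, symmetric powers of $\Omega_X$ have no proper subsheaves of small degree. We deduce that a twist of $\Omega_X$ by a multiple of $L$ becomes nef, away from finitely many curves, almost as soon as it becomes big. Its volume is then governed by Chern numbers, and this gives Theorem \ref{thm:estimate}. Applying that theorem on an extremal ray of the nef cone, we bound $m$. Finally we prove Theorem \ref{thm:criterion}.

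\subsection{The projectivized tangent and cotangent bundles}
\label{ss:bundles}

In this subsection and the next, $L$ is a nef class on $X$ with $L^3=1$ and $m(L)>0$, and $L$ is a positive multiple of a rational class. Let $\pi\colon X\to\bar X$ be the contraction defined by $L$. It contracts no divisor, because $m(L)>0$. Let $n$ be the number of irreducible curves that it contracts, and put $c=c_2(X)\cdot L\geq0$.

Let $\cE$ be $\Omega_X$ or $T_X$. Let $p\colon W=\PP(\cE)\to X$ be the bundle with $p_*\cO(k)=\Sym^k\cE$, let $\xi$ be the class of $\cO(1)$, and put $M_s=\xi+sL$. We omit pullbacks from the notation. Since $c_1(\cE)=0$,
\begin{equation}
\label{eq:segre}
M_s^4\cdot L=6s^2-c,\qquad M_s^5=10s^3-5cs+c_3(\cE).
\end{equation}
Here $c_3(T_X)=e(X)=-c_3(\Omega_X)$.

Call $M_s$ \emph{almost nef} if there are finitely many curves in $X$ such that $M_s$ is nonnegative on every curve of $W$ that does not map onto one of them. Define
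\[
v(s)=\vol(M_s),\qquad \tau=\inf\{s: v(s)>0\},\qquad \sigma=\inf\{s: M_s\text{ is almost nef}\}.
\]
We add a subscript $\Omega$ or $T$ when we need to specify $\cE$. If $A$ is ample and $a>0$ is small, then $L-aA$ is nonnegative on all curves not contracted by $\pi$. Hence $0\leq\sigma<\infty$.

\begin{lemma}
\label{lem:gap}
Let $\cF\subset\Sym^d\cE$ be a nonzero subsheaf. Either $\cF=\Sym^d\cE$ outside a closed set of dimension at most one, or $-c_1(\cF)\cdot L^2\geq m(L)$.
\end{lemma}

\begin{proof}
As $T_X\cong\wedge^2\Omega_X$, the bundle $\Sym^d\cE$ is a direct summand of a tensor power of $\Omega_X$. Torsion-free quotients of such a power have pseudoeffective determinant, since $K_X$ is pseudoeffective \cite{CP19}. So $-c_1(\cF)$ is pseudoeffective. The Ricci-flat metrics on $X$ have holonomy $SU(3)$, so $\Sym^d\cE$ is stable for every polarization. Thus $c_1(\cF)\not\equiv0$ unless the first alternative holds, and then $-c_1(\cF)\in\cS(X)$.
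\end{proof}

\begin{lemma}
\label{lem:volumes}
Put $\epsilon(\Omega_X)=2$ and $\epsilon(T_X)=1$. Then:
\begin{enumerate}
\item $c\leq 6\sigma^2$;
\item $v(s)\leq\int_\tau^s\big(30\max\{u,\sigma\}^2-5c\big)\,du$ for $s\geq\tau$;
\item $v(s)\geq 10s^3-5cs+c_3(\cE)+\epsilon(\cE)\,n$ for $s>\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $a$ such that $aL$ is very ample on $\bar X$. Let $S\in|aL|$ be very general, and put $W_S=p^{-1}(S)$. The surface $S$ misses the contracted curves, so $L|_S$ is ample. It contains none of the countably many curves excluded in the definition of almost nefness for rational $u>\sigma$. Therefore $M_u|_{W_S}$ is nef for all $u>\sigma$. It is ample for $u\gg0$, hence for all $u>\sigma$, and its volume is $a(6u^2-c)$. This proves (1). For $u>\tau$ we have $a\,v'(u)\leq 5\vol(M_u|_{W_S})$ by \cite[Corollary C]{BFJ09}. The right side is nondecreasing in $u$, which proves (2).

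For (3) we may assume that $sL$ is rational. For large and divisible $k$, consider the sheaf $\mathcal V_k=\pi_*(\Sym^k\cE)(ksL)$ on $\bar X$. By Fujita vanishing on $W_S$, the sheaves $\mathcal V_k(jS)|_S$ have no higher cohomology for any $j\geq0$. So for $i\geq2$ the group $H^i(\mathcal V_k(jS))$ is independent of $j\geq 0$, and it vanishes by Serre's theorem. Since $R^2\pi_*=0$, we get
\[
h^0(W,kM_s)\geq\chi(\mathcal V_k)=\chi(W,kM_s)+\operatorname{length}R^1\pi_*\Sym^k\cE .
\]
By \eqref{eq:segre}, it remains to show that this length is at least $\epsilon(\cE)\,n\,k^5/120+O(k^4)$.

Let $C$ be a contracted curve. It is smooth and rational, because $R^1\pi_*\cO_X=0$. Its normal bundle $\cN$ has degree $-2$. There is an exact sequence $0\to\cK\to\cE|_C\to\cG\to0$, where $(\cK,\cG)=(\cN^*,\Omega_C)$ if $\cE=\Omega_X$, and $(\cK,\cG)=(T_C,\cN)$ if $\cE=T_X$. Let $\mathfrak a$ be the kernel of the surjection of algebras $\Sym\cE\to\Sym\cG$, the latter formed over $\cO_C$. For $r\leq k$, let $\cQ_C$ be the degree $k$ part of $(\Sym\cE)/\mathfrak a^r$. This is a quotient of $\Sym^k\cE$ supported on $C$. It has a filtration with graded pieces
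\[
\Sym^j\cN^*\otimes\Sym^b\cK\otimes\Sym^{k-b}\cG,\qquad j,b\geq0,\quad j+b<r .
\]
For $\cE=\Omega_X$ take $r=k$. Riemann-Roch on $C$ gives
\[
-\chi(\cQ_C)=\sum_{j+b<k}(j+1)(b+1)(2k-j-3b-1)=\frac{k^5}{60}+O(k^4).
\]
For $\cE=T_X$ take $r=\theta k$ with $\theta=2/3$. Then
\[
-\chi(\cQ_C)=\sum_{j+b<\theta k}(j+1)(k-b+1)(k-j-3b-1)
=\Big(\frac{\theta^3}{6}-\frac{\theta^4}{4}+\frac{\theta^5}{15}\Big)k^5+O(k^4),
\]
and the coefficient is $32/3645>1/120$.

The map $\Sym^k\cE\to\bigoplus_C\cQ_C$ is surjective outside a finite set. As $R^2\pi_*=0$, it induces a surjection on $R^1\pi_*$. So the length is at least $\sum_C h^1(\cQ_C)\geq-\sum_C\chi(\cQ_C)$.
\end{proof}

\begin{lemma}
\label{lem:fiber}
Let $W'\to W$ be a birational morphism from a smooth projective variety. Let $Q$ be a nef and big class on $W'$ such that $M_s-Q$ is effective. Let $q\le1$ be the volume of $Q$ on a general fiber of $W'\to X$. Then $Q^5\leq 27s^3q$. In particular $\tau\geq0$, and $v(s)\leq27s^3$ for $s\geq0$.
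\end{lemma}

\begin{proof}
Put $q_j=Q^{5-j}\cdot L^j$, so that $q_3=q$. Let $C$ be the intersection of two general members of a high multiple of $L$. The bundle $\cE$ is $L$-semistable by Lemma \ref{lem:gap}. By the restriction theorem of Mehta-Ramanathan and Flenner on $\bar X$, the bundle $\cE|_C$ is semistable of degree zero. So $\xi$ is nef on $\PP(\cE|_C)$ with $\xi^3=0$, and $\xi-\delta L$ is not pseudoeffective there for any $\delta>0$.

It follows that $Q-(s+\delta)L$ is not big on the preimage of $C$ in $W'$. Siu's inequality on this 3-fold gives $q_2\leq3sq_3$. By log concavity $q_0/q_1\leq q_1/q_2\leq q_2/q_3\leq 3s$, so $q_0\leq27s^3q_3$. The last assertion follows by Fujita approximation.
\end{proof}

\begin{lemma}
\label{lem:bigNef}
Suppose that $v(s)>0$. Let $d>12$ be an integer with $d\geq324s^3/v(s)$, and suppose that $m(L)>(d+3)^3s$. Then
\[
\sigma\leq \frac{d+3}{d-12}\,s .
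\]
\end{lemma}

\begin{proof}
We only use the strict inequalities $d+3>324s^3/v(s)$ and $m(L)>(d+3)^3s$. So we may increase $s$ slightly and assume that $sL$ is rational. Take $k$ large and divisible, and let $kB$ be a general member of $|kM_s|$. Let $kQ$ be the moving part of this linear system on a log resolution $W'$ of its base ideal. We may assume that $Q^5\geq v(s)/2$. By Lemma \ref{lem:fiber}, the fiber volume of $Q$ satisfies $q\geq v(s)/54s^3$. Let $\cJ$ be the multiplier ideal of $(d+3)B$, and put
\[
\cF=p_*\big(\cO(d)\otimes\cJ\big)=p_*\big(\omega_{W/X}\otimes\cO(d+3)\otimes\cJ\big)\subset\Sym^d\cE .
\]

\emph{Step 1: $\cF\neq0$.} A general fiber $F'$ of $W'\to X$ maps birationally onto a fiber $F\cong\PP^2$ of $p$. Let $H$ be the class of a line. On $F'$ we have $Q^2=q$ and $Q\cdot H\leq1$, so $Q-(q/3)H$ is big by (F4). Hence the Seshadri constant of $(d+3)Q$ at a general point of $F'$ is at least $(d+3)q/3>2$. By Kawamata-Viehweg vanishing on the blowup of that point, the adjoint system $\cO_F(d)\otimes\cJ((d+3)B|_F)$ has a nonzero section. Multiplier ideals commute with restriction to a general fiber, so $\cF\neq0$.

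\emph{Step 2: $B$ has small multiplicities.} We use the following theorem \cite{PT18}, \cite[Theorem 21.1]{HPS18}. If $f$ is a projective surjection of complex manifolds and $(\mathcal M,h)$ is a line bundle with a semipositively curved singular metric, then the $L^2$ metric on $f_*(\omega_f\otimes\mathcal M\otimes\cJ(h))$ is semipositively curved, and so is its determinant.

Let $\vartheta$ be a smooth form in the class $L$. The bundle $\cO(d+3)$ has a metric with curvature $(d+3)([B]-sp^*\vartheta)$. Applying the theorem over open sets where $\vartheta$ has a potential, we see that $c_1(\cF)+(d+3)s\rk(\cF)L$ is pseudoeffective. Therefore
\[
-c_1(\cF)\cdot L^2\leq(d+3)^3s<m(L).
\]
By Lemma \ref{lem:gap}, $\cF=\Sym^d\cE$ outside a finite union of curves $\Sigma$. We may assume that $\Sigma$ contains the curves contracted by $\pi$. Since $\cO(d)$ is relatively generated, $\cJ$ is trivial outside $p^{-1}(\Sigma)$. As $\dim W=5$, the divisor $B$ has multiplicity less than $5/(d+3)$ at all points outside $p^{-1}(\Sigma)$.

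\emph{Step 3: the bound on $\sigma$.} Let $\sigma'$ be the least number such that $M_{\sigma'}\cdot Z\geq0$ for every curve $Z\subset W$ mapping onto a curve not contained in $\Sigma$. Then $\sigma\leq\sigma'<\infty$. Fix such a curve $Z$, with normalization $g\colon\tilde Z\to W$, and put $\ell=L\cdot Z$.

The bundle $g^*p^*\cE$ has rank three and degree zero, and its Harder-Narasimhan slopes are at least $-\sigma'\ell$. So they are at most $2\sigma'\ell$. The same upper bound holds for $g^*p^*\Omega_X$, for either choice of $\cE$. Now $\Omega_W$ is an extension of $\Omega_{W/X}\subset p^*\cE(-1)$ by $p^*\Omega_X$, and $-\xi\cdot Z\leq\sigma'\ell$. Hence all slopes of $g^*\Omega_W$ are at most $3\sigma'\ell$.

Let $\mu$ be the multiplicity of $B$ along $Z$. The leading term along $Z$ of the equation of $kB$ is a nonzero section of $\Sym^{k\mu}(g^*\Omega_W)\otimes g^*\cO(kM_s)$. Consequently
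\[
M_s\cdot Z\geq-3\mu\sigma'\ell\geq-\frac{15\sigma'}{d+3}\,\ell .
\]
This holds for every such $Z$. So $\sigma'\leq s+15\sigma'/(d+3)$, which is the assertion.
\end{proof}

\subsection{Jets along the diagonal}

\begin{lemma}
\label{lem:diagonal}
If $m(L)>32$, then
\[
\frac{10}{3}\leq\int_0^{1600}u^5\,v_\Omega(2/u)\,du .
\]
In particular $v_\Omega(8)\geq v_0$ for an absolute constant $v_0>0$.
\end{lemma}

\begin{proof}
Let $k$ run over the positive reals for which $kL$ is integral. Filter $H^0(X\times X,kL\boxtimes kL)$ by the order of vanishing along the diagonal $\Delta$. The space has dimension $k^6/36+o(k^6)$, and its $j$-th graded piece embeds in
\[
H^0(X,\Sym^j\Omega_X\otimes\cO(2kL))=H^0(\PP(\Omega_X),j\xi+2kL).
\]
For $j=uk$ with $u$ bounded, the last space has dimension at most $k^5u^5v_\Omega(2/u)/120+o(k^5)$. The error is uniform in $u$, by continuity of the volume. So if no nonzero section vanishes along $\Delta$ to order greater than $tk$, for any $k$, then
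\begin{equation}
\label{eq:count}
\frac{10}{3}\leq\int_0^{t}u^5\,v_\Omega(2/u)\,du .
\end{equation}
By Lemma \ref{lem:fiber} the integrand is at most $216u^2$, so the integral over $[0,1/4]$ is at most $9/8$. Thus \eqref{eq:count} fails for $t=1/4$. Fix $k$ and a section $\phi$ vanishing along $\Delta$ to order exactly $j>k/4$. Let $f$ be its leading term, a nonzero section of $\Sym^j\Omega_X\otimes\cO(2kL)$.

We claim that the Seshadri constant of $L$ at a very general point is at least $1/40$. Suppose not. Then there is an algebraic family of pointed curves $x\in C_x$, with $x$ ranging over a dense subset of $X$, such that $L\cdot C_x<\mult_x(C_x)/40$. For a general member, the divisor $D_x$ of $\phi|_{X\times\{x\}}$ has multiplicity $j$ at $x$, and its tangent cone is $\{f_x=0\}$. Let $j'$ be its multiplicity along $C_x$. Differentiating in the parameter \cite[Proposition 2.3]{EKL95} gives a member of $|kL|$ that does not contain $C_x$ and has multiplicity at least $j-j'$ at $x$. Hence $j-j'\leq k/40<j/10$.

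So the plane curve $\{f_x=0\}$ has multiplicity at least $9j/10$ at a tangent direction of $C_x$. Choose coordinates in which this point is $[0:0:1]$, and give them the weights $(1,1,-2)/\sqrt6$. Every monomial of $f_x$ then has weight at least $7j/(10\sqrt6)>k/16$. Thus $f$ is $SL_3$-unstable at the generic point of $X$.

Kempf's optimal destabilizing flag \cite{Kem78} is unique, so it is defined over $\mathbb C(X)$. It consists of saturated subsheaves $0=\cF_0\subset\dots\subset\cF_r=\Omega_X$, with quotients $\cG_i$, and weights $\lambda_1>\dots>\lambda_r$ satisfying
\[
\textstyle\sum\lambda_i\rk\cG_i=0,\qquad \sum\lambda_i^2\rk\cG_i=1 .
\]
These relations force $\lambda_1-\lambda_r\geq1$. By optimality, the lowest weight $\mu$ occurring in $f$ is greater than $k/16$. By Ramanan and Ramanathan \cite[\S1]{RR84}, there is a homogeneous polynomial of some degree $a>0$ on the weight $\mu$ space that does not vanish on the weight $\mu$ part of $f$, and that transforms under the Levi subgroup by the character $\prod_i(\det\cG_i)^{a\mu\lambda_i}$. Evaluating it on $f$ gives, outside codimension two, a nonzero section of $\cO(2akL)\otimes\bigotimes_i(\det\cG_i)^{a\mu\lambda_i}$. We intersect with $L^2$ and use Lemma \ref{lem:gap}:
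\[
2k\;\geq\;\mu\sum_{i<r}(\lambda_i-\lambda_{i+1})\big(-c_1(\cF_i)\cdot L^2\big)\;\geq\;\frac{k}{16}\,m(L).
\]
This contradicts $m(L)>32$ and proves the claim.

Let $E_x$ be the exceptional divisor over a very general point $x$. By the claim, $L-E_x/40$ is nef. If $L-tE_x$ is effective, then $0\leq(L-E_x/40)^2\cdot(L-tE_x)=1-t/1600$. Restricting sections to $X\times\{x\}$, we see that \eqref{eq:count} holds with $t=1600$. Finally $v_\Omega(2/u)\leq v_\Omega(8)$ for $u\geq1/4$, so $10/3-9/8\leq 1600^6\,v_\Omega(8)$.
\end{proof}

Lemmas \ref{lem:bigNef} and \ref{lem:diagonal} give an absolute constant $R_0$ such that
\begin{equation}
\label{eq:nine}
m(L)\geq R_0\quad\Longrightarrow\quad\sigma_\Omega<9 .
\end{equation}

We also record a continuity property. If $L$ is any nef and big class such that $L^2$ is positive on $\Psef(X)\setminus\{0\}$, then $m$ is continuous at $L$. Indeed, for $L'$ near $L$ the ratio $(L'^2\cdot D)/(L^2\cdot D)$ is near $1$, uniformly in $D\in\cS(X)$. This applies to every ample class.

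\begin{proof}[Proof of Theorem \ref{thm:estimate}]
By continuity we may assume that each $L_i$ is a multiple of a rational class. Write $c_i$, $v_i$, $\tau_i$, $\sigma_i$ for the invariants of $(X_i,L_i)$. By \eqref{eq:nine} and Lemma \ref{lem:volumes}(1), the $c_i$ are bounded. Pass to a subsequence with $c_i\to c$.

For either choice of $\cE$, there are $s_1,\eta>0$ such that $v_i(s_1)\geq\eta$ for large $i$. For $\Omega$ this is Lemma \ref{lem:diagonal}. For $T\cong\wedge^2\Omega$ we have $\sigma_i<18$ by \eqref{eq:nine}, and we apply Lemma \ref{lem:volumes}(3) with $s$ large. Thus $0\leq\tau_i\leq s_1$, and we may assume that $\tau_i\to\tau$.

The function $v_i^{1/5}$ is concave on $[\tau_i,\infty)$. So $v_i(\tau_i+\delta)\geq\eta\,\delta^5/(s_1+1)^5$ for $0<\delta\leq1$. Apply Lemma \ref{lem:bigNef} with $s=\tau_i+\delta$, and let first $i\to\infty$, then $d\to\infty$, then $\delta\to0$. This gives $\limsup\sigma_i\leq\tau$. By Lemma \ref{lem:volumes}(1) and (2), we have $c\leq6\tau^2$ and
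\[
\limsup_i v_i(s)\leq V(s):=
\begin{cases}
10(s^3-\tau^3)-5c(s-\tau)&\text{if } s\geq\tau,\\
0&\text{if } s\leq\tau .
\end{cases}
\]
Comparing with Lemma \ref{lem:volumes}(3) at any $s>\tau$, we obtain
\[
c_3(\cE)+\epsilon(\cE)\,n\leq5c\tau-10\tau^3\leq20(c/6)^{3/2}.
\]
The last step maximizes over $\tau\geq0$. The two choices of $\cE$ give the first inequality of the theorem.

For the second inequality take $\cE=\Omega$. If $\tau=0$ then $c=0$. Otherwise write $c=6\kappa\tau^2$ with $0\leq\kappa\leq1$. The integrands in Lemma \ref{lem:diagonal} are at most $216u^2$, so we may pass to the limit. Substituting $u=2y/\tau$, we get
\[
\frac{10}{3}\leq\int_0^{2/\tau}u^5V(2/u)\,du
=\frac{64}{\tau^3}\int_0^1\big(10(y^2-y^5)-30\kappa(y^4-y^5)\big)\,dy
=\frac{64}{\tau^3}\Big(\frac53-\kappa\Big).
\]
Hence $(c/6)^{3/2}=\kappa^{3/2}\tau^3\leq\kappa^{3/2}(32-96\kappa/5)$. The right side increases on $[0,1]$, and its value at $\kappa=1$ is $64/5$. So $20(c/6)^{3/2}\leq256$.
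\end{proof}

\subsection{Passing to an extremal ray of the nef cone}

The next lemma says that $m$ stays large when the class moves by a bounded amount.

\begin{lemma}
\label{lem:move}
Let $\eta>0$ and $a=\eta/13$. Let $L$ be an ample class as in \S\ref{ss:bundles}, with $m(L)\geq\max\{R_0,72/a\}$. If $y$ is nef, $L^2\cdot y\leq2$ and $y^3\geq\eta$, then $m(y)\geq a^2m(L)/16$.
\end{lemma}

\begin{proof}
By (F4) we have $L\cdot y^2\leq4$ and $y^3\leq8$, and $y-aL$ is big. Let $D$ be a prime divisor. Write $y-aL\equiv bD+B$, where $b\geq0$ and $B$ is effective and does not contain $D$. Intersecting with $L^2$ gives $b\leq2/m(L)\leq a/36$.

By \eqref{eq:nine}, for all but finitely many curves $C\subset X$ the slopes of $\Omega_X$ on the normalization of $C$ are at most $18\,L\cdot C$. Suppose that such a curve lies in $D$, but not in $B$ or in the singular locus of $D$. The conormal map $\cO(-D)|_C\to\Omega_X|_C$ is nonzero, so $D\cdot C\geq-18\,L\cdot C$. Thus
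\[
y\cdot C\geq(a-18b)\,L\cdot C\geq(a/2)\,L\cdot C .
\]
This applies to general hyperplane sections of $D$. So $y\cdot H\cdot D\geq(a/2)\,L\cdot H\cdot D$ for every nef class $H$. Taking $H=y$ and then $H=L$ gives $y^2\cdot D\geq(a/2)^2L^2\cdot D$. The last inequality extends to all pseudoeffective $D$, and $(y^3)^{2/3}\leq4$.
\end{proof}

\begin{proposition}
\label{prop:hermite}
If $X$ satisfies the hypotheses of Theorem \ref{thm:main}, then $m$ is bounded on the union of the ample cones of the minimal models of $X$.
\end{proposition}

\begin{proof}
Suppose that $L_i$ is ample on a minimal model $X_i$ and that $m(L_i)\to\infty$. We may assume that $L_i^3=1$ and that $L_i$ is a multiple of a rational class. Since $|e(X)|\geq2$, Theorem \ref{thm:estimate} with $n=0$ has the following consequence. For any ample classes $z_i$ on $X_i$ with $m(z_i)\to\infty$,
\begin{equation}
\label{eq:twoSided}
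(z_i^3)^{1/3}<c_2(X_i)\cdot z_i<33\,(z_i^3)^{1/3}\qquad\text{for large }i .
\end{equation}

Put $u=10^{-6}$. We claim that for large $i$, every nef class $y$ on $X_i$ with $L_i^2\cdot y=1$ has $y^3\geq u^3$. If not, then along a subsequence we find, on the segment from $L_i$ to an offending class, an ample class $y_i$ with $L_i^2\cdot y_i=1$ and $y_i^3=u^3$. Put $z_i=y_i+uL_i$. By Lemma \ref{lem:move}, the inequalities \eqref{eq:twoSided} apply to $y_i$ and $z_i$ as well as to $L_i$. The upper bounds for $y_i$ and $L_i$ give $c_2(X_i)\cdot z_i<66u$. On the other hand $z_i^3\geq3u^2$, so the lower bound gives $c_2(X_i)\cdot z_i>u^{2/3}=100u$. This contradiction proves the claim.

So for large $i$ every nonzero nef class on $X_i$ is big, and $\Nef(X_i)$ is rational polyhedral by (F2). Let $y_i$ span one of its extremal rays, with $L_i^2\cdot y_i=1$. The dual face of the cone of curves has dimension $\rho-1$, and it is spanned by curves contracted by $y_i$. Hence there are at least $\rho-1$ such curves. By the claim and Lemma \ref{lem:move}, $m(y_i)\to\infty$. We rescale $y_i$ to have volume one and apply Theorem \ref{thm:estimate} with $n=h^{1,1}-1$:
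\[
2h^{2,1}-2=2n-e(X)\leq256,\qquad 3h^{1,1}-2h^{2,1}-1=n+e(X)\leq256 .
\]
This contradicts the hypothesis on $X$.
\end{proof}

\subsection{Reduction theory}

We now turn to Theorem \ref{thm:criterion}. We need three known results, which we state in the form we use.

\begin{theorem}[Birkar \cite{Bir23}]
\label{thm:birkar}
There is an integer $k_0>0$ with the following property. If $X'$ is a projective $\QQ$-factorial 3-fold with canonical singularities and $K_{X'}\sim0$, and $D$ is a nef and big Weil divisor on $X'$, then $|k_0D|$ defines a birational map.
\end{theorem}

\begin{theorem}[Serebrennikov \cite{Ser26}; for ample classes see also Szendr\H{o}i \cite{Sze99}]
\label{thm:finite}
On a Calabi-Yau 3-fold $X$, the classes of big and movable integral divisors of a given volume form finitely many $\PsAut(X)$-orbits.
\end{theorem}

\begin{theorem}[Looijenga {\cite[Proposition 4.1 and Application 4.14]{Loo14}}]
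\label{thm:looijenga}
Let $G$ be a group of automorphisms of a lattice, preserving an open convex cone $C$ that contains no line. Let $C^+$ be the convex hull of the rational points of the closure of $C$. If $G\cdot\Pi\supset C$ for some rational polyhedral cone $\Pi\subset C^+$, then $G$ has a rational polyhedral fundamental domain on $C^+$.
\end{theorem}

\begin{proposition}
\label{prop:voronoi}
Under the hypothesis of Theorem \ref{thm:criterion}, there is a rational polyhedral cone $\Pi\subset\Psef(X)$ whose translates under $\PsAut(X)$ cover the big cone.
\end{proposition}

\begin{proof}
Consider the closed convex set
\[
\cR=\{\beta\in N^1(X)^*:\ \beta\cdot D\geq1\text{ for all }D\in\cS(X)\}.
\]
It is $\PsAut(X)$-invariant and lies in the dual cone $\Psef(X)^\vee$. It contains $A^2$ for any ample divisor $A$.

\emph{Step 1.} We claim that
\begin{equation}
\label{eq:volumeBound}
\vol(y)\leq R^3(\beta\cdot y)^3\qquad\text{for all }\beta\in\cR,\ y\in\Psef(X).
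\end{equation}
Adding a small multiple of $A^2$, we may assume that $\beta$ is in the interior of $\Psef(X)^\vee$. Let $L$ maximize the volume on the compact set $\{y\in\Psef(X):\beta\cdot y=1\}$. Then $L$ is big. Also $N(L)=0$, since otherwise a multiple of $P(L)$ in this set would have larger volume. So $L$ is nef on some minimal model. The volume is differentiable at $L$, with derivative $3L^2$ computed on that model \cite{BFJ09}. Hence $L^2=(L^3)\beta$, and so $m(L)\geq(L^3)^{1/3}$. As $\beta$ is interior, $m$ is continuous at $L$. Thus $m(L)\leq R$, which proves \eqref{eq:volumeBound}.

\emph{Step 2.} We claim that $\cR$ lies in the interior of $\Psef(X)^\vee$. Suppose that $\beta\in\cR$ vanishes on a nonzero pseudoeffective class $x$. By \eqref{eq:volumeBound}, $\vol(x+tA)=O(t^3)$ as $t\to0$. On the other hand, every $y\in\Mov(X)$ satisfies $\vol(y+tA)\geq3t^2\,y\cdot A^2$. For a linear system without fixed part, this is seen by resolving the base locus and expanding the cube of the moving part plus $tA$. The general case follows by continuity. Taking $y=P(x)$, we get $P(x)=0$. So $x$ is the class of the effective divisor $N(x)$, and $\beta$ vanishes on a prime divisor. This contradicts $\beta\in\cR$.

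\emph{Step 3.} Given a compact subset of the interior of $\Psef(X)^\vee$, only finitely many $D\in\cS(X)$ take a value at most $1$ somewhere on it. So $\cR$ is locally a polyhedron. For a vertex $\beta$ of $\cR$, let $\Pi_\beta$ be the cone generated by the finitely many $D\in\cS(X)$ with $\beta\cdot D=1$. These classes span $N^1(X)$.

If $y$ is big, the function $\beta\mapsto\beta\cdot y$ has compact sublevel sets on $\cR$. So it attains its minimum at a vertex $\beta$, and then $y\in\Pi_\beta$ by Farkas' lemma. Thus the cones $\Pi_\beta$ cover the big cone.

\emph{Step 4.} It remains to show that the vertices form finitely many orbits; we then take $\Pi$ to be the sum of the $\Pi_\beta$ over a set of representatives. Let $\beta$ be a vertex, and let $D$ be a sum of $\rho$ linearly independent classes in $\cS(X)$ on which $\beta$ equals $1$. Then $D$ is integral and big, and $\beta\cdot D=\rho$. By Theorem \ref{thm:birkar}, applied on a $D$-minimal model, $|k_0D|$ defines a birational map. So its moving part $M$ is big, and $\beta\cdot M\leq k_0\rho$.

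By \eqref{eq:volumeBound}, $\vol(M)\leq(k_0\rho R)^3$. This volume is an integer, because $M$ is nef on a smooth minimal model. By Theorem \ref{thm:finite}, after applying an element of $\PsAut(X)$ we may assume that $M$ belongs to a fixed finite set. For each $M$ in that set, $\{\beta\in\cR:\beta\cdot M\leq k_0\rho\}$ is compact, so it contains finitely many vertices.
\end{proof}

We must still divide $\Pi$ into finitely many chambers. We do not know that its generators are effective, so we argue by integrality instead of applying \cite{BCHM10} to $\Pi$.

\begin{lemma}
\label{lem:index}
There is an integer $I>0$ such that for every contraction $X\dashrightarrow X'$ as in (F2) and every Weil divisor $D$ on $X'$, the divisor $ID$ is Cartier.
\end{lemma}

\begin{proof}
The crepant exceptional divisors over $X'$ are those contracted by $X\dashrightarrow X'$, and there are fewer than $\rho$ of them. Extract them one at a time \cite[Corollary 1.4.3]{BCHM10}. This gives extremal divisorial contractions $X_0\to\dots\to X_r=X'$ of $\QQ$-factorial 3-folds, where $r<\rho$ and $X_0$ is a minimal model. So $X_0$ is smooth.

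Suppose that $I_j$ works on $X_j$, and let $E\subset X_j$ be the exceptional divisor of the next contraction. By adjunction and bend and break \cite{Kaw91}, there is a contracted curve $C$ with $0<-E\cdot C\leq4$. The pullback of a Weil divisor on $X_{j+1}$ is $\tilde D+bE$, where $\tilde D$ is the strict transform and $b=(I_j\tilde D\cdot C)/(-I_jE\cdot C)$. The denominator of $b$ is at most $4I_j$. Cartier divisors of degree zero on $C$ descend to Cartier divisors, by the contraction theorem. So $I_{j+1}=I_j\,(4I_j)!$ works on $X_{j+1}$.
\end{proof}

\begin{proposition}
\label{prop:chambers}
Let $X$ be any Calabi-Yau 3-fold. Let $\Pi\subset\Psef(X)$ be a rational polyhedral cone with an ample class in its interior. Then $\Pi\cap\Mov(X)$ is rational polyhedral. It is the union of finitely many rational polyhedral cones $\Pi\cap\Nef(X_j)$, where the $X_j$ are minimal models of $X$, including $X$ itself.
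\end{proposition}

\begin{proof}
We begin with an observation. Let $f\geq0$ be a concave function on an open convex cone $C\subset N^1(X)$. Suppose that $f$ is linear on each chamber of a locally finite decomposition, and that these linear pieces take values in $I^{-1}\mathbb Z$ on integral classes. Let $\Pi'$ be a rational polyhedral cone in the closure of $C$. By concavity $f$ is the minimum of its pieces, so each piece is nonnegative on $\Pi'$. Evaluating on integral generators of $\Pi'$ assigns to each piece a vector with entries in $I^{-1}\mathbb Z_{\geq0}$. By Dickson's lemma, only finitely many of these vectors are minimal. So on $\Pi'\cap C$ the function $f$ is the minimum of finitely many of its pieces.

First take $f(y)=P(y)\cdot A^2$ on the big cone, with $A$ an ample divisor. It is concave because $N(y)$ is convex, and its pieces have bounded denominators by (F2) and Lemma \ref{lem:index}. A big class $y$ is movable if and only if $f(y)\geq y\cdot A^2$. So finitely many rational linear inequalities define a cone $\Pi'\subset\Pi$ with the same big classes as $\Pi\cap\Mov(X)$. Both cones are closed and convex and have nonempty interior, so they are equal.

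Next, on the interior of $\Mov(X)$ define $f(y)=c_2(X')\cdot y$ for $y\in\Nef(X')$. By (F3), this function is well defined, nonnegative and concave, and it bends along every wall. So it agrees with $c_2(X')$ exactly on the chamber of $X'$. On the interior of $\Pi'$ it is the minimum of finitely many forms $c_2(X_j)$. The regions of $\Pi'$ on which one of these forms is smallest are rational polyhedral. Those of full dimension cover $\Pi'$ and are the cones $\Pi\cap\Nef(X_j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Enlarge the cone $\Pi$ of Proposition \ref{prop:voronoi} so that it has an ample class in its interior, and apply Proposition \ref{prop:chambers}. The translates of the rational polyhedral cone $\Pi\cap\Mov(X)$ cover the interior of $\Mov(X)$. By Theorem \ref{thm:looijenga}, part (2) of Conjecture \ref{conj:cone} holds.

Put $\Pi_j=\Pi\cap\Nef(X_j)$. An ample class on a minimal model $X'$ lies in $g\Pi_j$ for some $j$ and some $g\in\PsAut(X)$. This forces $\Nef(X')=g\Nef(X_j)$, and hence $X'\cong X_j$. So there are finitely many minimal models up to isomorphism.

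Now take $X'=X$. For each $j$, the elements $g$ with $g\Nef(X_j)=\Nef(X)$, if there are any, form a single coset $\Aut(X)g_j$. The sum of the corresponding cones $g_j\Pi_j$ is a rational polyhedral subcone of $\Nef(X)$, and its $\Aut(X)$-translates cover the ample cone. By Theorem \ref{thm:looijenga}, part (1) holds.
\end{proof}

Theorem \ref{thm:main} now follows from Proposition \ref{prop:hermite} and Theorem \ref{thm:criterion}.

Proposition \ref{prop:chambers} also justifies Remark \ref{rem:effective}. Every effective class lies in a cone $\Pi$ as in that proposition. So effective nef classes lie in $\Nef^+(X)$, and effective movable classes lie in $\Mov^+(X)$. Conversely, the proposition shows that every rational class in $\Mov(X)$ is nef on some minimal model, and semiampleness makes it effective.

\section{Examples}
\label{sec:examples}

To apply Theorem \ref{thm:main} one needs only the Hodge numbers. If $K_X\sim0$ and $e(X)\neq0$, then $\pi_1(X)$ is automatically finite, by the Beauville-Bogomolov decomposition.

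\begin{example}[Toric hypersurfaces]
The Hodge numbers in the Kreuzer-Skarke list \cite{KS00} range up to $491$. The theorem applies, for instance, to every Calabi-Yau 3-fold with $(h^{1,1},h^{2,1})$ equal to $(2,272)$, $(272,2)$, $(11,491)$ or $(491,11)$. It does not matter whether the divisor classes or the complex structure come from a toric variety.
\end{example}

\begin{example}[An infinite pseudoautomorphism group]
Let $a_2,a_3,a_4$ be general forms of degrees $6,9,12$ on $\PP^2$, and consider the Weierstrass fibration
\[
y^2-a_3^2=x(x^2+a_2x+a_4).
\]
Its singular points are the $108$ nodes $x=y=a_3=a_4=0$. Blowing up the section $(x,y)=(0,a_3)$ gives a projective small resolution $X$ with $K_X\sim0$. A smooth Calabi-Yau Weierstrass fibration over $\PP^2$ has Euler number $-540$, so $e(X)=-540+2\cdot108=-324$. Thus Theorem \ref{thm:main} applies.

Every general pair consisting of an elliptic curve and a point on it occurs as a fiber together with the value of this section. So the section has infinite order, and translation by it generates an infinite subgroup of $\PsAut(X)$. In particular $\Mov(X)$ is not rational polyhedral.
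\end{example}

\begin{example}[Doubles of log Calabi-Yau 3-folds]
As in \cite{Li23}, let $Y$ be a smooth projective 3-fold with a K3 fibration $f\colon Y\to\PP^1$ such that $-K_Y=f^*\cO(1)$ and $H^3(Y,\mathbb C)=0$. Let $X\to Y$ be the double cover branched along two smooth fibers. Then $K_X\sim0$. Since $H^1(\cO_Y)=H^2(\cO_Y)=0$, we have $e(Y)=2+2\rho(Y)$, and so
\[
e(X)=2e(Y)-48=4\rho(Y)-44 .
\]
Write $\rho(Y)=1+r+w$. Here $r\leq20$ is the Picard number of the generic fiber, and $w$ is the sum over all fibers of the number of components minus one. Each reducible fiber occurs twice in $X$, so $h^{1,1}(X)\geq1+r+2w\geq2\rho(Y)-21$. Hence
\[
3h^{1,1}(X)-2h^{2,1}(X)=e(X)+h^{1,1}(X)\geq6\rho(Y)-65 .
\]
Therefore the cone conjecture holds for $X$, and for all its smooth projective deformations, as soon as $\rho(Y)\geq54$. This includes the case where $Y$ is the mirror of the sextic double solid, which has a fiber with $53$ components \cite{Prz13}.
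\end{example}

\end{document}
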